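\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\pw}{\operatorname{pw}}
\newcommand{\lc}[1]{\langle #1\rangle}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\begin{document}
\title{The largest prime factor of most values\\ of a cubic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

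\begin{abstract}
Let $f$ be an irreducible cubic polynomial, such as $n^3+2$. We prove that, for large $X$, more than five eighths of the values $f(n)$ with $n\in(X,2X]$ have a prime factor exceeding $X^{1+1/56}$, and more than two thirds have one exceeding $X^{1+1/72}$.
\end{abstract}

\section{Introduction}

No polynomial of degree at least $2$ in one variable is known to take infinitely many prime values. A weaker problem, going back to Chebyshev, is to show that an irreducible $f$ often has values $f(n)$ with a prime factor much larger than $n$. For $n^2+1$, Hooley \cite{hooleyquad} found prime factors of size $n^{11/10}$, and his exponent has been raised several times since; see Grimmelt and Merikoski \cite{gm}.

For $n^3+2$, Hooley \cite{hooleycubic} reached the exponent $1+\frac1{30}$ subject to an unproved hypothesis on short Kloosterman sums. Heath-Brown \cite{hb} showed unconditionally that a positive proportion of the $n\in(X,2X]$ give a prime factor above $X^{1+\varpi}$, with $\varpi=10^{-303}$. Irving \cite{irving} increased this to $\varpi=10^{-52}$, his argument giving a proportion of about $10^{-101}$. Ermoshin \cite{ermoshin} extended Heath-Brown's theorem to all monic irreducible cubics, with an unspecified exponent. Very recently Hu \cite{hu} and Lee \cite{lee} have treated arbitrary degree. Lee's exponent $\varpi$ and proportion are explicit, and for cubics both are below $10^{-92}$.

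These results all concern a very small share of the integers $n$. Our purpose is to obtain a power gain for the majority of them.

\begin{thm}\label{mainthm}
Let $f$ be an irreducible cubic with integer coefficients and fix $0\le\varpi<\frac1{55}$. Put
$$b=1+16\int_0^\varpi\frac{1+u}{1-41u}\,du,\qquad c(\varpi)=\frac{101-20b-\sqrt{1+40b-8b^2}}{102}.$$
Then $f(n)$ has a prime factor greater than $X^{1+\varpi}$ for at least $(c(\varpi)+o(1))X$ integers $n\in(X,2X]$. We have
$$c(\tfrac1{56})>0.627,\qquad c(\tfrac1{72})>0.66705,\qquad c(\tfrac1{500})>0.73.$$
\end{thm}

A large proportion has consequences which a merely positive one does not. For example, every set of integers of lower density at least $\frac38$ in $(X,2X]$ contains $\gg X$ integers $n$ for which $f(n)$ has a prime factor above $X^{1+1/56}$. Since $c(\frac1{72})>\frac23$ we can also treat three polynomials at once.

\begin{cor}
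Let $f_1,f_2,f_3$ be irreducible cubics with integer coefficients. If $X$ is large then there are at least $X/1000$ integers $n\in(X,2X]$ for which each of $f_1(n),f_2(n),f_3(n)$ has a prime factor greater than $X^{1+1/72}$. This applies, for instance, to three consecutive values of $n^3+2$.
\end{cor}

The arguments of \cite{hb,irving,ermoshin,lee} bound from below the number of divisors of $f(n)$ which are a little larger than $X$ and have a special shape. We need instead an upper bound for the number of \emph{prime} divisors of that size, and for this we must understand all moduli. A root of $f$ modulo $q$ corresponds to an algebraic integer $\alpha$ of norm about $q$. Heath-Brown sums along the lines $\alpha+t$, $t\in\Z$, and meets a Kloosterman sum whose length is the cube root of its modulus. His $q$-analogue of van der Corput's method succeeds when that modulus factorises well, and the other lines have to be discarded.

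We use the lines $\alpha+t\omega$ for many directions $\omega$. Each direction gives a different modulus. When no three directions are coplanar, a Fourier argument shows that nearly every $\alpha$ lies on the expected number of usable lines, so nothing need be discarded. The outcome is Proposition \ref{level}, a level of distribution for moduli up to $X^{1+1/55}$. We insert it into Hooley's sieve argument \cite{hooleyquad}. Chebyshev's identity alone cannot give a proportion above $\frac23$, and to pass this point we use a second moment for the small primes. That idea is due to Cassels \cite{cassels} and was applied to smooth values of polynomials by Mine \cite{mine}.

The true proportion is conjectured to be $1-\rho(3/(1+\varpi))$, where $\rho$ is Dickman's function (see Martin \cite{martin}). This is about $0.95$, so Theorem \ref{mainthm} is not expected to be sharp. Its range of $\varpi$ also stops short of Hooley's conditional value $\frac1{30}$.

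Throughout, $X$ is large and $\eps$ is an arbitrarily small positive number, not necessarily the same at each occurrence. Implied constants may depend on $f$, $\eps$, the parameter $\eta$ and any fixed smooth functions. We write $e(x)=e^{2\pi ix}$, and $\pw(n)$ for the product of the prime powers $p^k\|n$ with $k\ge2$. The number of roots of $f$ modulo $q$ is $\nu(q)$. We use the standard facts that $\nu(p^k)\ll1$ and
\begin{equation}\label{mertens}
\sum_{p\le x}\frac{\nu(p)\log p}{p}=\log x+O(1).
\end{equation}

\section{A Level of Distribution Beyond $X$}

We may assume that the leading coefficient $a$ of $f$ is positive. Let $\theta$ be $a$ times a root of $f$, so that $\theta$ is an algebraic integer, and put $K=\Q(\theta)$ and $\cO=\Z[\theta]$. Choose invertible integral ideals $\fc$ representing the classes in the Picard group of $\cO$. Let $\Delta$ be the product of $2a$, the absolute discriminant of $\cO$ and the norms of these ideals. Ideals coprime to $\Delta$ factorise uniquely into primes.

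An ideal $\fq$ coprime to $\Delta$ will be called \emph{cyclic} if $\cO/\fq\cong\Z/q\Z$, where $q=N(\fq)$. In that case there is a unique class $n_\fq\pmod q$ with $an_\fq\equiv\theta\pmod\fq$. This gives a bijection between the cyclic ideals of norm $q$ and the roots of $f$ modulo $q$. A cyclic ideal of norm $q$ has exactly one divisor of norm $d$ for each $d|q$.

Fix smooth functions $\psi,g$ with compact support in $(0,\infty)$ and write
$$R_q=\twosum{n}{q|f(n)}\psi\Big(\frac nX\Big)-\hat\psi(0)\frac{\nu(q)X}{q}.$$

\begin{prop}\label{level}
Fix $\eta>0$ and suppose that $H,D\ge1$ satisfy
$$H^{55}\le X^{1-\eta},\qquad D^4H^{41}\le X^{1-\eta}.$$
If $|\lambda_d|\le1$, and $\lambda_d$ is supported on squarefree $d\le D$, then
$$\sum_d\lambda_d\twosum{d|q}{(q,\Delta)=1}g\Big(\frac q{XH}\Big)R_q\ll X^{1-\eta/200}.$$
\end{prop}

In the rest of this section we reduce the proposition to two estimates. The hypotheses persist when $D$ is decreased, so by a dyadic subdivision it is enough to obtain the bound $X^{1-\eta/120+\eps}$ when $D/2<d\le D$. For cyclic $\fq$ of norm $q$ let
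\begin{equation}\label{poisson}
R(\fq)=\sum_{n\equiv n_\fq\ (\mathrm{mod}\ q)}\psi\Big(\frac nX\Big)-\hat\psi(0)\frac Xq=\frac Xq\sum_{h\ne0}\hat\psi\Big(\frac{hX}q\Big)e\Big(\frac{hn_\fq}q\Big),
\end{equation}
and let $R(\fq)=0$ for other ideals. Thus $R_q$ is the sum of $R(\fq)$ over $N(\fq)=q$. We write $\fq=\fa\fd$ with $N(\fd)=d$, and we restrict attention to those $\fa$ for which $\fa\fc$ is principal, $\fc$ being one of our representatives. Let $\cC$ be the set of $\alpha\in\cO$ such that $\alpha\cO=\fa_\alpha\fc$ with $\fa_\alpha$ integral and coprime to $\Delta$. It is a union of residue classes modulo $\Delta N(\fc)$.

Put $A=(XH/D)^{1/3}$. We give $K_\R=K\otimes\R$ the Euclidean length $|\cdot|$ for which $1,\theta,\theta^2$ is orthonormal. By Dirichlet's unit theorem there is a fixed smooth $V$, compactly supported in $\{\xi\in K_\R:N(\xi)>0\}$, whose translates by the units of norm $1$ sum to $1$ whenever $N(\xi)$ lies in a prescribed compact subset of $(0,\infty)$. The sum to be estimated is therefore
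$$S=\sum_{\alpha\in\cO}V\Big(\frac\alpha A\Big)B(\alpha),\qquad B(\alpha)=1_\cC(\alpha)\sum_{\fd}\lambda_{N(\fd)}\,g\Big(\frac{N(\fa_\alpha\fd)}{XH}\Big)R(\fa_\alpha\fd).$$
There are $O(1+X/A^3)$ relevant $n$ with $an-\theta\in\fa_\alpha$, and each $an-\theta$ has $O(X^\eps)$ ideal divisors coprime to $\Delta$. For $\alpha/A$ in the support of $V$ we deduce that $B(\alpha)\ll X^\eps(1+X/A^3)$ and $\sum|B(\alpha)|\ll X^{1+\eps}$. Summing over such $\alpha$ then gives
\begin{equation}\label{Bnorm}
\sum|B(\alpha)|^2\ll X^{1+\eps}(1+X/A^3).
\end{equation}

For $\xi\in K_\R$ let $\lc\xi$ be the coefficient of $\theta^2$ in $\xi$. The pairing $\lc{\xi\xi'}$ is unimodular on $\cO$, and the lattice dual to an invertible ideal is its inverse. We define a cross product by
$$\lc{(\alpha\times\omega)\xi}=\det(\alpha,\omega,\xi)\qquad(\xi\in K_\R),$$
determinants being taken in the basis $1,\theta,\theta^2$. If $\alpha,\omega\in\cO$ then $\alpha\times\omega$ lies in
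$$\omega^\perp=\{\beta\in\cO:\lc{\beta\omega}=0\}.$$
We call $\omega\in\cO$ primitive if its coordinates are coprime. In that case the value of $\alpha\times\omega$ determines, and is determined by, the line $\alpha+\Z\omega$.

Next we set $\sigma=\eta/60$ and
$$J=HX^\sigma,\quad Z=\big(X^\sigma(1+H/D)\big)^{2/3},\quad T=\frac AZ,\quad P_1=\frac T{DJ^2},\quad P_2=\frac T{J^4}.$$
Since $D^4H^{41}(1+H/D)^{14}\ll X^{1-\eta}$, we have
\begin{equation}\label{sizes}
DZ^7J^{14}\le A,\qquad Z^{3/2}\le2J,\qquad P_1,P_2\ge Z^6J^{10}.
\end{equation}
Let $\mathcal P$ be the set of pairs $(\fp_1,\fp_2)$ of first degree prime ideals with distinct norms $p_i\in(P_i,2P_i]$. Define $w(0)=0$ and
$$w(\beta)=\#\{(\fp_1,\fp_2)\in\mathcal P:\beta\in\fp_1\fp_2\}\quad(\beta\neq0),\qquad\kappa=\sum_{\mathcal P}\frac1{p_1p_2}.$$
Then $w(\beta)\ll1$ for $|\beta|\le X^{O(1)}$, and $(\log X)^{-2}\ll\kappa\ll1$ by the prime ideal theorem. By a \emph{direction} we mean a primitive $\omega\in\cO$ with $|\omega|\ll Z$ and $\pw(N(\omega))\le X^\eps$. The following two lemmas are proved in the next two sections.

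\begin{lem}\label{first}
For every direction $\omega$ we have
$$\sum_\alpha V\Big(\frac\alpha A\Big)w(\alpha\times\omega)B(\alpha)\ll X^{1-\sigma+\eps}.$$
\end{lem}

\begin{lem}\label{second}
There is a nonempty set $\Omega$ of directions such that
$$\sum_\alpha V\Big(\frac\alpha A\Big)^2\Big|\kappa-\frac1{\#\Omega}\sum_{\omega\in\Omega}w(\alpha\times\omega)\Big|^2\ll A^3Z^{-3/2}.$$
\end{lem}

These lemmas, with (\ref{Bnorm}) and Cauchy's inequality, show that
$$\kappa S\ll X^{1-\sigma+\eps}+\big(Z^{-3/2}X^{1+\eps}(A^3+X)\big)^{1/2}\ll X^{1-\sigma/2+\eps},$$
because $A^3+X=X(1+H/D)$. Proposition \ref{level} follows.

\section{First Estimate: Sums Along Lines}

Fix a direction $\omega$. We insert (\ref{poisson}) into the definition of $B$. The terms with $|h|>HX^\eps$ are negligible, and there are $O(D)$ ideals $\fd$. Since $DA^3/J=X^{1-\sigma}$, Lemma \ref{first} will follow if we show, for each $\fd$ and each $0<|h|\le J$, that
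\begin{equation}\label{linegoal}
\sum_\alpha G(\alpha)w(\alpha\times\omega)\Phi(\alpha)\ll X^\eps A^3/J.
\end{equation}
Here $G$ is smooth, vanishes unless $\alpha/A$ is in the support of $V$, and satisfies $G\ll1$ and $\nabla G\ll1/A$. The function $\Phi(\alpha)$ equals $e(hn_\fq/N(\fq))$ if $\alpha\in\cC$ and $\fq=\fa_\alpha\fd$ is cyclic, and is zero otherwise.

We first describe $\Phi$ on a line. For $\omega=1$, formulae of this kind are in \cite{hb}, \cite{ermoshin} and \cite[Section 3]{lee}. Let
$$\alpha=\alpha(t)=\alpha_0+t\omega,\qquad\beta=\alpha_0\times\omega\ne0,\qquad Q=N(\beta),$$
and write $\alpha^*=N(\alpha)/\alpha$, which is a polynomial in $t$ with coefficients in $\cO$. For any $\xi\in\cO$ we have $\lc{\alpha(\alpha\times\xi)}=0$ and
$$\lc{\theta\alpha(\alpha\times\xi)}=N(\alpha)\det(1,\xi/\alpha,\theta)=-\lc{\alpha^*\xi}.$$
Hence
\begin{equation}\label{basic}
\alpha(\alpha\times\xi)\in\Z-\lc{\alpha^*\xi}\theta.
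\end{equation}
In particular we may write $\alpha_0\beta=x_0+y_0\theta$ and $\omega\beta=x_1+y_1\theta$, and then
\begin{equation}\label{ydef}
y(t):=y_0+y_1t=-\lc{\alpha^*\omega},\qquad x_0y_1-x_1y_0=Q\det(\alpha_0,\omega,\theta^2/\beta)=Q.
\end{equation}
The conjugates of $\beta$ are $(\alpha^{(j)}\omega^{(k)}-\alpha^{(k)}\omega^{(j)})/(\theta^{(k)}-\theta^{(j)})$ for $j<k$. With $\mu=\omega/\alpha$, Vandermonde's formula therefore gives
$$Q=N(\alpha)^2\det(1,\mu,\mu^2)=\det(\alpha,\omega,\alpha^*\omega^2)=\lc{\alpha^*\omega^2\beta}.$$
If we put $\zeta(t)=(\omega^2\beta)\times\alpha(t)$, it follows from (\ref{basic}) that
\begin{equation}\label{key}
\alpha(t)\zeta(t)=\Pi(t)+Q\theta,\qquad\lc{\omega\zeta(t)}=\lc{\omega^2\beta^2}=y_1^2,
\end{equation}
where $\Pi\in\Z[t]$. Note that $\Pi(t)\ll A^3Z^3$ when $|\alpha(t)|\ll A$.

\begin{lem}\label{phase}
For integers $t$ with $N(\alpha(t))>0$ we have
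$$\Phi(\alpha(t))=e\Big(-\frac{hN(\fc)\Pi(t)}{adQN(\alpha(t))}\Big)u(t)v(t)\prod_{p\|Q,\ p\nmid d\Delta}f_p(t),$$
where $|u|,|v|\le1$ and the following hold.
\begin{enumerate}
\item The function $v$ has period $d$. The function $u$ has a period which is $O(\pw(dQ))$ and is coprime to the primes in the product.
\item If $p|y(t)$ then $f_p(t)=0$, and otherwise $f_p(t)=e(k_phy_1^2\overline{y(t)}/p)$, where $p\nmid k_p$ and the bar denotes an inverse modulo $p$.
\item If a prime $p$ in the product divides $y_1$ then $p\nmid y_0$ and $p|N(\omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with the last assertion. If $p|Q$ and $p|y_i$ then $p|x_i$, as is seen by taking norms. So when $p\|Q$, (\ref{ydef}) shows that $p$ does not divide both $y_0$ and $y_1$. If $p|y_1$ then $p^3|N(\omega)Q$, whence $p|N(\omega)$.

For $\alpha\in\cC$ the ideal $\fq=\fa_\alpha\fd$ is cyclic if and only if $\cO/(\alpha\fd+p\cO)$ has at most $p$ elements for every $p\nmid\Delta$. This condition at $p$ depends only on $t\pmod p$. By (\ref{key}) it is automatic when $p\nmid dQ$. Since $\alpha\beta\in\Z+y(t)\theta$, it also holds when $p\nmid dy(t)$.

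Now suppose that $\alpha\in\cC$ and that $\fq$ is cyclic. Let $m=N(\alpha)/N(\fc)$ and let $n$ represent $n_\fq$. By (\ref{key}) the integer
$$\Pi+aQn=\alpha\zeta+Q(an-\theta)$$
belongs to the cyclic ideal $\fa_\alpha$, so it equals $mz$ for some $z\in\Z$. Then
$$\frac n{md}=\frac z{adQ}-\frac\Pi{adQm}.$$
By the Chinese Remainder Theorem, $e(hz/(adQ))$ is a product over $p^k\|adQ$ of factors $e(hb_pz/p^k)$, where $p\nmid b_p$ and $b_p$ is independent of $t$.

If $p|\Delta$ then $p\nmid dm$ and $mz\equiv\Pi\pmod{p^k}$. So $z\pmod{p^k}$ depends only on $t\pmod{p^kN(\fc)}$. If $p\nmid\Delta$ we divide by $\alpha$ in $\cO_p=\cO\otimes\Z_p$ and obtain
\begin{equation}\label{zcong}
z\alpha^*\equiv N(\fc)\zeta\pmod{Q\fd\cO_p}.
\end{equation}
This congruence depends only on $t\pmod{p^k}$. It also determines $z\pmod{p^k}$. Indeed, if $z'\alpha^*\in Q\fd\cO_p$ then $z'm/Q$ lies in $\fq\cO_p\cap\Q_p=md\Z_p$, so that $p^k|z'$.

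We put into $v$ the factors and local conditions for the primes dividing $d$ but not $Q$. We put into $u$ the condition $\alpha\in\cC$, the factors for $p|\Delta$, and the factors and local conditions for the other primes with $p^2|dQ$. The primes which remain have $p\|Q$ and $p\nmid d\Delta$. For these we multiply (\ref{zcong}) by $\omega$ and apply $\lc{\cdot}$, which gives
$$-zy(t)\equiv N(\fc)y_1^2\pmod p.$$
As $p\nmid(y_0,y_1)$, this forces $p\nmid y(t)$, and we obtain the stated form of $f_p$.
\end{proof}

We now apply the $q$-analogue of van der Corput's method, as in \cite{hb}.

\begin{lem}\label{vdc}
Suppose that $|\beta|\ll AZ$, $w(\beta)>0$ and $|Q|\ge A^3/J^3$. Let $r=\pw(dQ)$. For any interval $I$ of length at most $T$ we have
$$\sum_{t\in I}u(t)v(t)\prod_{p\|Q,\ p\nmid d\Delta}f_p(t)\ll X^\eps r^{1/4}T/J.$$
\end{lem}

\begin{proof}
Choose a pair counted by $w(\beta)$, so that $p_1p_2|Q$. Let $q_1=dp_1$ and $q_2=p_2$, and let $q_0$ be the product of the primes $p\|Q$ with $p\nmid d\Delta p_1p_2$. Then $T/q_1\asymp J^2$ and $T/q_2\asymp J^4$. By (\ref{sizes}),
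\begin{equation}\label{q0}
q_0\ll\frac{A^3Z^3}{P_1P_2}\le\frac{T^2}{J^8},\qquad rq_0\gg\frac{|Q|}{P_1P_2}\ge Z^3J^{15}.
\end{equation}
If $|U|,|F|\le1$ and $U$ has period $q\le T$, then shifting $t$ by multiples of $q$ and using Cauchy's inequality gives
$$\Big|\frac1T\sum_{t\in I}U(t)F(t)\Big|^2\ll\frac qT+\max_{1\le l\le T/q}\Big|\frac1T\sum_{t,\,t+lq\in I}F(t+lq)\overline{F(t)}\Big|.$$
We use this first with $q_1$ and then with $q_2$. The sum in the lemma is found to be
\begin{equation}\label{twice}
\ll T/J+T\max|\Sigma/T|^{1/4},
\end{equation}
where $\Sigma$ runs over sums of $u'(t)\prod_{p|q_0}f_p'(t)$ on subintervals of $I$. Here
$$f_p'(t)=f_p(t+l_1q_1+l_2q_2)\overline{f_p(t+l_1q_1)f_p(t+l_2q_2)}f_p(t),$$
$u'$ is defined in the same way, and $1\le l_1\ll J^2$, $1\le l_2\ll J^4$.

Let $q_3$ be the product of the primes $p|q_0$ which divide $hl_1l_2y_1$. By Lemma \ref{phase} we have $q_3\ll J^7Z^3$. If $p|q_3$ then $f_p'$ is $1$ outside at most four residue classes. If $p\nmid q_3$ then $f'_p$ is an additive character of a rational function with at most four poles, all simple. As $p$ is odd, the zero of $y(t)$ really is a pole. By Weil's bound the complete sum of $f_p'$ against any additive character is then $O(p^{1/2})$. It follows that
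$$\frac1{q_0}\sum_{t\ (\mathrm{mod}\ q_0)}e\Big(\frac{jt}{q_0}\Big)\prod_{p|q_0}f_p'(t)\ll X^\eps\Big(\frac{(j,q_3)}{q_0}\Big)^{1/2}.$$
We split $\Sigma$ into residue classes modulo the period of $u$ and complete each sum. Using (\ref{q0}), this gives
$$\Sigma\ll X^\eps\big(T(q_3/q_0)^{1/2}+rq_0^{1/2}\big)\ll X^\eps rT/J^4.$$
The lemma now follows from (\ref{twice}).
\end{proof}

The factor $r^{1/4}$ is harmless on average.

\begin{lem}\label{powerful}
We have
$$\twosum{\beta\in\omega^\perp}{0<|\beta|\ll A|\omega|}\min\big(\pw(dN(\beta))^{1/4},J\big)\ll X^\eps A^2|\omega|.$$
\end{lem}

\begin{proof}
Write $\beta=s\beta_0$ with $s\geq1$ and $\beta_0$ primitive, and let $r=\pw(dN(\beta_0))$. Then $\pw(dN(\beta))\le s^4r$. Factorise $r=r'r''$, where $r'$ is composed of primes dividing $dN(\omega)$ and $r''$ is coprime to $dN(\omega)$. There are $O(X^\eps)$ choices for $r'$, while $r''$ is a powerful number of size $O((A|\omega|/s)^3)$.

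Let $r_1=r'/(r',d)$, so that $r_1\ge r'^{1/2}$ since $d$ is squarefree. The number $r_1r''$ divides $N(\beta_0)$ and is coprime to its cofactor. Hence $\fr=\beta_0\cO+r_1r''\cO$ is an invertible ideal of norm $r_1r''$, and there are $O(X^\eps)$ such ideals for each $r$. Define $k\ge1$ by $\lc{\fr\omega}=k\Z$. Then $\fr\cap\omega^\perp$ has index $r_1r''/k$ in $\omega^\perp$.

By duality $\fr\omega\subseteq k\cO$. Taking norms gives $k^3|r_1r''N(\omega)$. Also $\beta_0N(\omega)\in k\cO$, so $k|N(\omega)$. Thus any prime $p|k$ with $p\|N(\omega)$ has $p^2|r_1$, whence $k\le\pw(N(\omega))r_1^{1/2}$. The index is therefore at least $X^{-\eps}r'^{1/4}r''$.

The lattice $\omega^\perp$ has determinant $\asymp|\omega|$, and a plane lattice of determinant $\delta$ has $O(Y^2/\delta+1)$ primitive points of length at most $Y$. So the sum in the lemma is
$$\ll X^\eps\sum_{s\ll A|\omega|}\sum_{r',r''}\Big(\frac{s(r'r'')^{1/4}A^2|\omega|}{s^2r'^{1/4}r''}+J\Big)\ll X^\eps\big(A^2|\omega|+J(A|\omega|)^{3/2}\big).$$
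By (\ref{sizes}) the first term dominates.
\end{proof}

We can now prove (\ref{linegoal}). As a function of a suitable coordinate of $\alpha$, the others being fixed, $N(\alpha\times\omega)$ is a cubic whose leading coefficient is a nonzero integer. So only $O(A^3/J)$ points $\alpha$ in the support of $G$ have $|Q|<A^3/J^3$, and we estimate their contribution trivially. On the remaining lines the first factor in Lemma \ref{phase} is $1+O(J^4Z^3/A^3)=1+O(1/J)$, so we may replace it by $1$.

The relevant part of each line is covered by $O(Z/|\omega|)$ intervals of length $T$, and on each of these $G$ has bounded variation. By partial summation, Lemma \ref{vdc} and the trivial bound, the line corresponding to $\beta$ contributes
$$\ll X^\eps\frac{A}{|\omega|J}\min\big(\pw(dN(\beta))^{1/4},J\big).$$
Lemma \ref{powerful} now gives (\ref{linegoal}), and Lemma \ref{first} is proved.

\section{Second Estimate: Averaging Over Directions}

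We select the directions by means of a conic over a finite field, adapting a construction of Erd\H os recorded in \cite{roth}.

\begin{lem}\label{conic}
There is a set $\Omega$ of directions with $\#\Omega\asymp Z^{3/2}$, any three of which are linearly independent.
\end{lem}

\begin{proof}
Take a prime $\ell\asymp Z^{3/2}$. A point of $\mathbb P^2(\F_\ell)$ defines a sublattice of $\cO$ of index $\ell^2$. By Minkowski's theorem the point is therefore represented by a primitive $\omega$ with $|\omega|\ll\ell^{2/3}\ll Z$.

There are $O(Z^{3-\eps/2})$ nonzero integers of size $O(Z^3)$ whose powerful part exceeds $Z^\eps$. Each is the norm of $O(Z^{\eps/6})$ elements of length $O(Z)$. So all but $o(\ell^2)$ points are represented by directions. Since $\mathrm{PGL}_3(\F_\ell)$ acts transitively on points, some nonsingular conic contains at least $\ell/2$ points of this kind. No three points of such a conic are collinear.
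\end{proof}

We show that this set satisfies Lemma \ref{second}. For $\xi$ in the torus $K_\R/\cO$ put
$$F_\omega(\xi)=\sum_{\alpha\in\cO}V\Big(\frac\alpha A\Big)\big(w(\alpha\times\omega)-\kappa\big)e(\lc{\xi\alpha}).$$
By Parseval's identity $\int|F_\omega|^2\ll A^3$, and our task is to prove that
\begin{equation}\label{vargoal}
\int\Big|\sum_{\omega\in\Omega}F_\omega(\xi)\Big|^2d\xi\ll Z^{3/2}A^3.
\end{equation}
The function $w(\alpha\times\omega)$ is constant on each line $\alpha+\Z\omega$. Poisson summation along these lines shows that $F_\omega(\xi)\ll X^{-10}$ outside
$$\mathfrak M_\omega=\{\xi:\|\lc{\xi\omega}\|\le X^\eps Z/A\},$$
where $\|\cdot\|$ is the distance to the nearest integer. Let $m(\xi)$ be the number of $\omega\in\Omega$ with $\xi\in\mathfrak M_\omega$. The region $m(\xi)\le2$ contributes $O(1+\sum_\omega\int|F_\omega|^2)$ to (\ref{vargoal}), which is acceptable. On the rest of the torus we have a pointwise bound.

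\begin{lem}\label{major}
If $m(\xi)\ge3$ then $F_\omega(\xi)\ll X^\eps A^3Z^4J^{-6}$ for every $\omega\in\Omega$.
\end{lem}

\begin{proof}
Choose three directions counted by $m(\xi)$ and let $k$ be the absolute value of their determinant, so that $1\le k\ll Z^3$. By Cramer's rule $k\xi$ is within $O(X^\eps Z^3/A)$ of $\cO$.

Write $\fe=\fp_1\fp_2$ and $E=P_1P_2$. If $\alpha\notin\Z\omega$ then, by orthogonality,
$$w(\alpha\times\omega)-\kappa=\sum_{\mathcal P}\frac1{p_1p_2}\twosum{\lambda\in\fe^{-1}/\cO}{\lambda\ne0}e\big(\lc{(\omega\times\lambda)\alpha}\big).$$
Using this formula for $\alpha\in\Z\omega$ as well changes $F_\omega(\xi)$ by $O(AE)$. For given $\fe$ and $\lambda$ the sum over $\alpha$ is $O(A^3)$, and it is negligible unless $\xi+\omega\times\lambda$ is within $X^\eps/A$ of $\cO$. In that case there is a $\gamma\in\cO$ with
$$\frac\gamma{p_1p_2}\equiv k(\omega\times\lambda)\pmod\cO,\qquad|\gamma|\ll X^\eps EZ^3/A.$$
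We make three observations about $\gamma$.

Firstly, $\lc{\gamma\omega}$ is a multiple of $p_1p_2$ and is $O(X^\eps EZ^4/A)$. By (\ref{sizes}) it must vanish, so $\gamma\in\omega^\perp$.

Secondly, $\fe^{-1}/\cO$ is a cyclic group of order $p_1p_2$. Hence $p_1p_2\det(\omega,\lambda,\lambda')\in\Z$ for all $\lambda'\in\fe^{-1}$. This shows that $\lc{\gamma\fe^{-1}}\subseteq\Z$, so $\gamma\in\fe$.

Thirdly, the map $\lambda\mapsto k(\omega\times\lambda)$ from $\fe^{-1}/\cO$ to $K/\cO$ is injective. Otherwise its kernel would contain some $\lambda\in\fp_i^{-1}\setminus\cO$. By (\ref{sizes}) we have $p_i\nmid kN(\omega)$. So $\omega$ would be congruent modulo $p_i$ to an integer multiple of $p_i\lambda$. This gives $\omega\in p_i\fp_i^{-1}$ and $p_i|N(\omega)$, which is a contradiction. We conclude that $\gamma\ne0$, and that $\gamma$ and $\fe$ determine $\lambda$.

There are thus $O(X^\eps(EZ^3/A)^2)$ possibilities for $\gamma$, and each arises from $O(1)$ terms. Consequently
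$$F_\omega(\xi)\ll AE+X^\eps\frac{A^3}E\Big(\frac{EZ^3}A\Big)^2\ll X^\eps AEZ^6.$$
The result follows since $E\le A^2Z^{-2}J^{-6}$.
\end{proof}

By linear independence, any three of the sets $\mathfrak M_\omega$ meet in a set of measure $O(X^\eps Z^3/A^3)$. Therefore
$$\int_{m(\xi)\ge3}m(\xi)^2\,d\xi\ll\int\binom{m(\xi)}3d\xi\ll X^\eps Z^{15/2}A^{-3}.$$
By Lemma \ref{major} the region $m(\xi)\ge3$ contributes
$$\ll Z^{3/2}A^3\cdot X^\eps Z^{14}J^{-12}$$
to (\ref{vargoal}). This is acceptable because $Z^{14}\ll J^{28/3}$ and $J\ge X^\sigma$. The proof of Lemma \ref{second}, and so of Proposition \ref{level}, is complete.

\section{Proof of Theorem \ref{mainthm}}

Let $A_p$ be the number of $n\in(X,2X]$ with $p|f(n)$. We first show that few prime factors lie just above $X$.

\begin{lem}\label{primes}
For fixed $0\le\varpi<\frac1{55}$ we have
$$\sum_{X<p\le X^{1+\varpi}}A_p\log p\le\Big(8\int_0^\varpi\frac{1+u}{1-41u}\,du+o(1)\Big)X\log X.$$
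\end{lem}

\begin{proof}
Fix a small $\eta>0$. Choose $\psi\ge1_{[1,2]}$ with $\hat\psi(0)\le1+\eta$. Choose $g\ge0$, supported in $[\frac12,2]$, with $\sum_{j\in\Z}g(x/2^j)=1$ for $x>0$, so that $\int g(x)\,dx/x=\log2$. For each $H=2^j=X^u$ with $1\le H\le2X^\varpi$ we sieve the sequence
$$g\Big(\frac q{XH}\Big)\twosum{n}{q|f(n)}\psi\Big(\frac nX\Big),\qquad(q,\Delta)=1,$$
to level $D=X^{(1-\eta-41u)/4}$.

To find the main terms, put $E_p(s)=1+\nu(p)/(p^s-1)$ for $p\nmid\Delta$. If $d$ is squarefree and coprime to $\Delta$ then
$$\twosum{d|q}{(q,\Delta)=1}\frac{\nu(q)}{q^s}=\prod_{p|d}(E_p(s)-1)\prod_{p\nmid d\Delta}E_p(s).$$
This is the Dedekind zeta function of $K$ times a function which is holomorphic and $O(d^{\eps-\Re s})$ for $\Re s\ge\frac34$. By Mellin inversion,
$$\twosum{d|q}{(q,\Delta)=1}g\Big(\frac q{XH}\Big)\frac{\nu(q)}q=C\log2\prod_{p|d}\big(1-E_p(1)^{-1}\big)+O(X^{-1/4}d^{\eps-3/4}),$$
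where $C$ is the residue at $s=1$ of the series with $d=1$. Mertens' theorem for $K$ gives
$$C\prod_{p<z,\ p\nmid\Delta}E_p(1)^{-1}\sim\frac{e^{-\gamma_0}}{\log z},$$
$\gamma_0$ being Euler's constant.

By (\ref{mertens}) the sieve has dimension $1$. We apply the upper bound linear sieve \cite[Theorem 11.13]{fi} with $z=D^{1/2}$, where its upper bound function takes the value $e^{\gamma_0}$. The weights are bounded by $1$ and supported on squarefree $d\le D$, so Proposition \ref{level} shows that the remainder is negligible. Uniformly in $j$ we obtain
$$\sum_pg\Big(\frac p{XH}\Big)A_p\le(2+o(1))\frac{(1+\eta)X\log2}{\log D}.$$
In this sum $\log p=(1+u+o(1))\log X$. The lemma follows on summing over $j$ and letting $\eta$ tend to $0$.
\end{proof}

Next we dispose of repeated prime factors. Since $\nu(p^k)\ll1$, the powers $p^k$ with $k\ge2$ and $p\le X$ contribute $O(X+\pi(X)\log X)=O(X)$ to $\sum_{X<n\le2X}\log f(n)$.

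We also claim that only $o(X)$ integers $n\in(X,2X]$ have $p^2|f(n)$ with $p>X$. Fix a small $\eta>0$. By Lemma \ref{primes} there are at most $(9\eta+o(1))X$ such $n$ with $p\le X^{1+\eta}$. For the others, $f(n)=kp^2$ with $k\ll X^{1-2\eta}$. Given $k$, the integer $n$ lies in one of $\nu(k)$ progressions modulo $k$, and $kf(n)$ is a square. By Hasse's bound this excludes at least a third of the classes modulo each large prime not dividing $k$. The large sieve then leaves $O((X/k)^{1/2}\log X)$ members of each progression, and the total is $O(X^{1-\eta+\eps})$. This proves the claim.

Let $\mathcal S$ be the set of $n\in(X,2X]$ for which $f(n)$ has no prime factor above $X^{1+\varpi}$, and write $\#\mathcal S=sX$. Define
$$L(n)=\twosum{p|f(n)}{p\le X^{1/2}}\frac{\log p}{\log X}.$$
We sum $\log f(n)/\log X=3+o(1)$ over $n\in\mathcal S$. By (\ref{mertens}) the primes in $(X^{1/2},X]$ contribute at most $(\frac12+o(1))X$. By Lemma \ref{primes} the larger primes contribute at most $(\frac{b-1}2+o(1))X$. Hence
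\begin{equation}\label{cheb}
3sX\le\sum_{n\in\mathcal S}L(n)+\Big(\frac b2+o(1)\Big)X.
\end{equation}
The number of $n\in(X,2X]$ with $q|f(n)$ is $\nu(q)(X/q+O(1))$. Applying this to primes and to products of two primes, we find from (\ref{mertens}) that
$$\sum_{X<n\le2X}L(n)=\Big(\frac12+o(1)\Big)X,\qquad\sum_{X<n\le2X}\Big(L(n)-\frac12\Big)^2=\Big(\frac18+o(1)\Big)X.$$
Cauchy's inequality now gives
\begin{align*}
\sum_{n\in\mathcal S}\Big(L(n)-\frac12\Big)&=\sum_{X<n\le2X}(1_{\mathcal S}(n)-s)\Big(L(n)-\frac12\Big)+o(X)\\
&\le\Big(\sqrt{s(1-s)/8}+o(1)\Big)X.
\end{align*}
Inserting this into (\ref{cheb}) we arrive at
$$5s-\sqrt{s(1-s)/2}\le b+o(1).$$
The left side is convex in $s$ and vanishes at $s=0$. It equals $b$ at the larger root of $51s^2-(20b+1)s+2b^2=0$, and this root is $1-c(\varpi)$. Therefore $1-s\ge c(\varpi)+o(1)$, as required.

Finally, we have
$$b=1+\frac{672}{1681}\log\frac1{1-41\varpi}-\frac{16\varpi}{41}.$$
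For $\varpi=\frac1{56},\frac1{72},\frac1{500}$ this gives $b<1.5197$, $b<1.33146$ and $b<1.0335$ respectively. These bounds yield the numerical values in Theorem \ref{mainthm}.

\end{document}
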